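\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\DeclareMathOperator{\Span}{Span}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{A short proof of dimension bounds for odd zeta values and their $p$-adic analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that $1,\zeta(3),\zeta(5),\ldots,\zeta(s-1)$ span a $\Q$-vector space of dimension at least $c\sqrt{s/\log s}$ for all large even $s$, where $c>0$ is a constant.
The same proof applies to the $p$-adic zeta values, with $c$ depending on $p$.
Both of Lai's bounds $(1.119\cdot\log s)/(1+\log 2)$ follow, with no numerical computation.
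In the classical case the order of growth $\sqrt{s/\log s}$ is due to Fischler; in the $p$-adic case it appears to be new.
The proof applies Siegel's lemma and the Schwarz lemma to the generating function of the zeta values, which satisfies a first-order difference equation.
\end{abstract}

\section{Introduction}

The numbers $1,\zeta(3),\zeta(5),\ldots$ are expected to be linearly independent over $\Q$, and so are $1,\zeta_p(3),\zeta_p(5),\ldots$ for every prime $p$.
(The $p$-adic zeta values are defined in \S\ref{sec:prel}.)
For an even integer $s$, put
\begin{align*}
d(s)&=\dim_\Q\Span_\Q\bigl(1,\zeta(3),\zeta(5),\ldots,\zeta(s-1)\bigr),\\
d_p(s)&=\dim_\Q\Span_\Q\bigl(1,\zeta_p(3),\zeta_p(5),\ldots,\zeta_p(s-1)\bigr).
\end{align*}
The following two theorems first showed that these dimensions are unbounded.

\begin{theorem}[Rivoal \cite{Riv}, 2000; Ball--Rivoal \cite{BR}, 2001]
As $s\to\infty$,
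\[
d(s)\ge\frac{1-o(1)}{1+\log 2}\cdot\log s.
\]
\end{theorem}

\begin{theorem}[Sprang \cite{Spr}, 2020]
For each prime $p$, as $s\to\infty$,
\[
d_p(s)\ge\frac{1-o(1)}{2(1+\log 2)}\cdot\log s.
\]
\end{theorem}

Both proofs apply a criterion of Nesterenko to explicit hypergeometric linear forms.
Lai improved both constants by removing from such forms a common factor of the kind introduced by Zudilin.

\begin{theorem}[Lai \cite{Lai}, 2024]\label{thm:Lai}
Let $p$ be a prime and let $\kappa=1.119356$. Then
\[
d(s)\ge\frac{\kappa}{1+\log 2}\cdot\log s
\qquad\text{and}\qquad
d_p(s)\ge\frac{\kappa}{1+\log 2}\cdot\log s
\]
for all even $s\ge s_0$ and all even $s\ge s_0(p)$, respectively.
\end{theorem}

More precisely, Theorems 1.3 and 1.4 of \cite{Lai} have $\kappa=1.009$.
The larger value is Claim 1.5 there, and it rests on a computer calculation.
In the classical case much more is known, through a proof that uses Siegel's lemma and a generalization of Shidlovsky's lemma.

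\begin{theorem}[Fischler \cite{Fis}, 2026]\label{thm:Fis}
For all large even $s$,
\[
d(s)\ge 0.21\sqrt{\frac{s-1}{\log(s-1)}}.
\]
\end{theorem}

The purpose of this paper is to give a simple proof of Theorem \ref{thm:Lai}.
It turns out to be easier to prove the following two stronger statements, by a single argument.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every even integer $s>120$,
\[
d(s)\ge c\sqrt{\frac{s}{\log s}}.
\]
\end{theorem}

\begin{theorem}\label{thm:main_p}
For every prime $p$ there is a constant $c_p>0$ such that, for every even integer $s>120p$,
\[
d_p(s)\ge c_p\sqrt{\frac{s}{\log s}}.
\]
\end{theorem}

Since $\log s=o(\sqrt{s/\log s})$, these results imply Theorem \ref{thm:Lai} with any constant in place of $\kappa$.
Theorem \ref{thm:main} is Fischler's theorem without its numerical constant, so only its proof is new.
For $d_p(s)$, we know of no earlier asymptotic bound better than Theorem \ref{thm:Lai}.
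We do not consider small $s$, and in particular we do not recover the numerical byproduct $d(76)\ge3$ of \cite{Lai}.

Apart from the definition and parity property of $p$-adic zeta values, we quote only textbook facts: Siegel's lemma, Chebyshev's upper bound for $\operatorname{lcm}(1,\ldots,m)$, the maximum principle and Cauchy's inequalities.
The proof does not use Nesterenko's criteria, Shidlovsky's lemma or the prime number theorem.

\subsection{Notation}

We write $|\cdot|$ for the usual absolute value, and $|\cdot|_p$ for the absolute value on $\CC_p$ with $|p|_p=1/p$.
The letter $K$ stands for $\CC$ in the \emph{classical case} and for $\CC_p$ in the \emph{$p$-adic case}; its absolute value is $|\cdot|_K$.
The $p$-adic logarithm is $\log_p$.
Let $D_m=\operatorname{lcm}(1,\ldots,m)$ and $D_0=1$.
Chebyshev's bound states that $\log D_m=O(m)$.
A polynomial $Q\in\Q[t]$ is \emph{integer-valued} if $Q(\Z)\subset\Z$.

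\subsection{An outline of the proof}

Consider the classical case, and let $d=d(s)$. The function $g(t)=-2\sum_{j\ge1}\zeta(2j+1)t^{2j}$ is meromorphic on $\CC$ and satisfies
\[
g(t+1)-g(t)=\frac1t+\frac1{t+1}.
\]
Let $n$ be large, and let $h$ be a small fixed proportion of $s$. We use an auxiliary function
\[
f=Q_0g+(Q_1g)'+\cdots+(Q_{h-1}g)^{(h-1)},
\]
where the $Q_i$ are integer-valued polynomials of degree $O(n)$ that vanish at all integers in $[-5n,5n]$.
The numbers $f^{(\lambda)}(k)$ with $0\le k<n$ and $0\le\lambda<s/2$ are linear forms in $1,\zeta(3),\ldots,\zeta(s-1)$. There are three steps.
\begin{itemize}
\item These forms have a common denominator of size $s^{O(n)}$.
\item By Siegel's lemma, $f$ can be made to vanish to order $\lfloor h/d\rfloor$ at $0,1,\ldots,n-1$, while the coefficients of the forms remain of size $s^{O(n)}$. By the Schwarz lemma, all the forms are then smaller than the trivial bound by a factor of about $2^{hn/d}$.
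\item By the difference equation, some rational combination of the forms equals $1$.
\end{itemize}
Cramer's rule now gives $2^{hn/d}\le s^{O(dn)}$, that is, $s=O(d^2\log s)$.
In the $p$-adic case the shift $t\mapsto t+1$ becomes $t\mapsto t+p$, and the Schwarz lemma is applied in $\CC_p$.

\subsection{Relation to earlier work}

The closest earlier work is Fischler's paper \cite{Fis}, and three ideas come from it.
The first is to use Siegel's lemma for this problem.
The second is to exploit denominators of size $s^{O(n)}$ instead of $e^{O(sn)}$.
The third is that the linear independence criterion only requires $1$ to lie in the span of the small linear forms.
Fischler's unknown is a rational function, and his zero estimate concerns the differential system of the polylogarithms.
Here the unknowns are polynomials multiplying $g$, and the zero estimate reduces to an easy linear case of H\"older's argument \cite{Hol} on the gamma function.

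Difference equations without rational solutions have recently been used to prove nonvanishing by Fischler, Lai, Sprang and Zudilin \cite[\S5]{FLSZ}, who count irrational odd zeta values, and by Li \cite[\S4]{Li}, who bounds the dimension spanned by Hurwitz zeta values of a given weight.
Li also cancels denominators with a polynomial vanishing on an arithmetic progression, and concludes by summing polar coefficients, as we do in Lemma \ref{lem:Holder}.
The pairing of Siegel's lemma with the Schwarz lemma is the classical scheme of Gelfond and Schneider.

\subsection{Structure of the paper}

Section \ref{sec:crit} contains the linear independence criterion, and Section \ref{sec:prel} the two difference equations.
From then on the two cases are treated together.
We define the linear forms in Section \ref{sec:setup}, and carry out the three steps above in Sections \ref{sec:arith}, \ref{sec:asym} and \ref{sec:nonv}.
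The theorems are deduced in Section \ref{sec:proof}.

\section{A linear independence criterion}\label{sec:crit}

Let $\Lambda$ be a finitely generated additive subgroup of $K$ containing $1$.
It is free of rank $d=\dim_\Q\Span_\Q\Lambda$.
Fix a $\Z$-basis of $\Lambda$.
For $y\in\Lambda$, let $H(y)$ be the largest of the usual absolute values of the coordinates of $y$.
The next lemma is a form of Siegel's criterion; for $K=\CC$ compare \cite[Proposition 1]{Fis}.

\begin{lemma}\label{lem:crit}
Let $B\ge1$ and $\varepsilon>0$. Suppose that $1$ is a $\Q$-linear combination of elements $y\in\Lambda$ satisfying $H(y)\le B$ and $|y|_K\le\varepsilon$. Then
\[
d\cdot d!\,H(1)\cdot B^d\varepsilon\ge1.
\]
\end{lemma}

\begin{proof}
We may assume that these elements $y_1,\ldots,y_m$ are linearly independent, so that $m\le d$.
Cramer's rule, applied to a nonzero $m\times m$ minor $z_0$ of their coordinate matrix, gives
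\[
z_0=z_1y_1+\cdots+z_my_m,\qquad z_i\in\Z,\quad |z_i|\le d!\,H(1)B^d\quad(0\le i\le m).
\]
If $K=\CC$, then $1\le|z_0|\le(|z_1|+\cdots+|z_m|)\varepsilon$.
If $K=\CC_p$, then $1\le|z_0|\,|z_0|_p\le|z_0|\varepsilon$.
\end{proof}

We also need the standard consequence of the pigeonhole principle.

\begin{lemma}[Siegel's lemma; see {\cite[Lemma 2.9.1]{BG}}]\label{lem:Siegel}
Consider at most $U/2$ homogeneous linear equations in $U$ unknowns, with integer coefficients of absolute value at most $B$, where $B\ge1$.
They have a nonzero solution in integers of absolute value at most $UB$.
\end{lemma}

\section{Preliminaries for zeta values}\label{sec:prel}

The two lemmas of this section are well-known properties of the logarithmic derivatives of Euler's and Morita's gamma functions. We include their proofs.

\subsection{The classical case}

\begin{lemma}\label{lem:g}
The series $g(t)=-2\sum_{j\ge1}\zeta(2j+1)t^{2j}$ extends to a meromorphic function on $\CC$ whose only poles are simple poles at the nonzero integers. It satisfies
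\[
g(t+1)-g(t)=\frac1t+\frac1{t+1},
\]
and $|g(t)|\le7|t|^2$ whenever $|t|\in\frac12+\Z$.
\end{lemma}

\begin{proof}
The extension is
\[
g(t)=-\sum_{m\ge1}\frac{2t^2}{m(m^2-t^2)}=\sum_{m\ge1}\Bigl(\frac2m-\frac1{m-t}-\frac1{m+t}\Bigr).
\]
The difference equation follows from the second sum by telescoping.
If $|t|\in\frac12+\Z$, then $|m^2-t^2|\ge\bigl|m-|t|\bigr|\,(m+|t|)\ge m/2$, so the first sum gives $|g(t)|\le4\zeta(2)|t|^2$.
\end{proof}

\subsection{The $p$-adic case}

As in \cite{Lai}, for an integer $i\ge2$ we set $\zeta_p(i)=L_p(i,\omega^{1-i})$, where $L_p$ is the Kubota--Leopoldt $L$-function and $\omega$ is the Teichm\"uller character.
The limit formula defining $L_p$ (see \cite{KL} or \cite[\S11.3]{Coh}) reads in this case
\begin{equation}\label{eq:KL}
k\,\zeta_p(k+1)=\lim_{e\to\infty}\sigma_e(k),\qquad
\sigma_e(k):=\frac1{p^e}\sum_{\substack{0<x<p^e\\ p\nmid x}}x^{-k}\qquad(k\ge1).
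\end{equation}
Since $L_p(\cdot,\chi)$ vanishes identically for odd $\chi$, we have $\zeta_p(i)=0$ for even $i$.

\begin{lemma}\label{lem:gp}
The series $g(t)=-\sum_{j\ge1}\zeta_p(2j+1)t^{2j}$ converges for $t\in\CC_p$ with $|t|_p<1$, and there it satisfies
\[
g(t+p)-g(t)=\sum_{\nu=1}^{p-1}\frac1{t+\nu}.
\]
\end{lemma}

\begin{proof}
Reducing $x$ modulo $p^e$ shows that $\sigma_{e+1}(k)-\sigma_e(k)\in p^{-1}\Z_p$.
As $\sigma_1(k)\in p^{-1}\Z_p$, we have $|\sigma_e(k)|_p\le p$ for all $e,k\ge1$.
For $|t|_p<1$, put
\[
g_e(t)=\frac1{p^e}\sum_{\substack{0<x<p^e\\ p\nmid x}}\log_p\Bigl(1+\frac tx\Bigr)=\sum_{k\ge1}(-1)^{k-1}\frac{\sigma_e(k)}{k}\,t^k.
\]
The $k$th term on the right has absolute value at most $pk|t|_p^k$, uniformly in $e$.
Hence, by \eqref{eq:KL}, the series $g(t)$ converges and $g_e(t)\to g(t)$.
Telescoping in each residue class of $x$ modulo $p$ gives
\[
g_e(t+p)-g_e(t)=\frac1{p^e}\sum_{\nu=1}^{p-1}\log_p\Bigl(1+\frac{p^e}{t+\nu}\Bigr).
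\]
Now let $e\to\infty$.
\end{proof}

\subsection{Common notation}

From now on, $g$ is the function of Lemma \ref{lem:g} or Lemma \ref{lem:gp}, and we use the following dictionary.
\[
\begin{array}{l|cccc}
 & K & \xi_i & \ell & I\\ \hline
\text{classical case} & \CC & \zeta(i) & 1 & \{0,1\}\\
p\text{-adic case} & \CC_p & \zeta_p(i) & p & \{1,\ldots,p-1\}
\end{array}
\]
Put $r(t)=\sum_{\nu\in I}1/(t+\nu)$. In both cases $g(t+\ell)=g(t)+r(t)$, and so
\begin{equation}\label{eq:shift}
g(t+k\ell)=g(t)+r_k(t),\qquad r_k(t):=\sum_{m=0}^{k-1}r(t+m\ell)\qquad(k\ge0).
\end{equation}
Note that $r_k$ is a sum of at most $2k\ell$ fractions $1/(t+\mu)$, with integers $0\le\mu\le k\ell$.

\section{Setup for the proof}\label{sec:setup}

\subsection{Parameters}

Fix an even integer $s>120\ell$. Let
\[
\Lambda=\Z+\Z\xi_3+\Z\xi_5+\cdots+\Z\xi_{s-1},
\]
with rank $d$ and height $H$ as in \S\ref{sec:crit}. Thus $d$ is $d(s)$ or $d_p(s)$. Define
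\[
h=\Bigl\lfloor\frac{s}{40\ell}\Bigr\rfloor,\qquad b=\Bigl\lfloor\frac hd\Bigr\rfloor.
\]
Then $h\ge3$, and
\begin{equation}\label{eq:h}
15\ell(h+1)\le\frac{3s}8+15\ell<\frac s2.
\end{equation}

Let $n$ be a large integer, and put $N=5\ell n$.
We write $X\le s^{O(n)}$ to mean that $X\le s^{Cn}$ for all $n\ge n_0$, where \emph{$C$ depends only on $\ell$}, while $n_0$ may also depend on $s$ and on the basis of $\Lambda$.
This notation absorbs any factor independent of $n$, any fixed power of $n$, and factors such as $2^{5N}$ or $\ell^{3N}$.

\subsection{Auxiliary functions}

For $1\le j\le N$, define
\[
P_j(t)=\binom{t+N}{2N+j},\qquad F_j(t)=P_j(t)g(t).
\]
The polynomial $P_j$ is integer-valued, has degree $2N+j\le3N$, and vanishes at all integers in $[-N,N]$. Also,
\begin{equation}\label{eq:P}
|P_j(t)|\le\binom{4N+j}{2N+j}\le2^{5N}\qquad(t\in\CC,\ |t|\le N+1).
\end{equation}
The function $F_j$ is analytic on $|t|<N+1$ in the classical case, and on $|t|_p<1$ in the $p$-adic case.
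So is our auxiliary function
\begin{equation}\label{eq:f}
f(t)=\sum_{i=0}^{h-1}\sum_{j=1}^{N}c_{i,j}F_j^{(i)}(t).
\end{equation}
The integers $c_{i,j}$ will be chosen in Lemma \ref{lem:choice}.

\subsection{Linear forms}

Put
\[
\Delta_n=D_{3N}\prod_{i=1}^{s}D_{\lfloor 3N/i\rfloor}.
\]
Chebyshev's bound gives $\log\Delta_n=O\bigl(N\sum_{i\le s}1/i\bigr)$, with an absolute implied constant. Hence
\begin{equation}\label{eq:Delta}
\Delta_n\le s^{O(n)}.
\end{equation}
Our linear forms are the numbers
\begin{equation}\label{eq:S}
S_{k,\lambda}=\Delta_n\,f^{(\lambda)}(k\ell)\qquad(0\le k<n,\ \ 0\le\lambda<s/2).
\end{equation}

\section{Arithmetic properties}\label{sec:arith}

The following lemma plays the role of \cite[Lemma 2]{Fis}.
See \cite{Far} for more on derivatives of integer-valued polynomials.

\begin{lemma}\label{lem:intval}
Let $Q$ be an integer-valued polynomial of degree at most $M$.
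\begin{enumerate}
\item[\textup{(1)}] For $0\le\lambda\le s$, we have $Q^{(\lambda)}(0)\cdot\prod_{i=1}^sD_{\lfloor M/i\rfloor}\in\Z$.
\item[\textup{(2)}] If $\mu\in\Z$ and $Q(-\mu)=0$, then $D_M\,Q(t)/(t+\mu)$ is integer-valued.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Let $\delta Q(t)=Q(t+1)-Q(t)$.
On polynomials of degree at most $M$ we have $\delta^{M+1}=0$, and Taylor's formula gives $\mathrm{d}/\mathrm{d}t=\log(1+\delta)=\sum_{m\ge1}(-1)^{m-1}\delta^m/m$.
So $Q^{(\lambda)}(0)$ is an integer combination of fractions $1/(m_1\cdots m_\lambda)$, where the $m_i$ are positive integers with sum at most $M$.
If they are arranged in decreasing order, then $m_i\le M/i$, and so $m_i$ divides $D_{\lfloor M/i\rfloor}$.

(2). By Newton's interpolation formula, $Q$ is an integer combination of the polynomials $\binom{t+\mu}{m}=\frac{t+\mu}{m}\binom{t+\mu-1}{m-1}$ with $1\le m\le M$.
\end{proof}

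\begin{lemma}\label{lem:arith}
For $1\le j\le N$, $0\le k<n$ and $0\le\lambda\le s-2$, the number $\Delta_nF_j^{(\lambda)}(k\ell)$ lies in $\Lambda$ and has height at most $s^{O(n)}$.
\end{lemma}

\begin{proof}
Let $Q(t)=P_j(t+k\ell)$ and $\widetilde Q(t)=Q(t)r_k(t)$.
We have $Q(-\mu)=0$ for all integers $0\le\mu\le k\ell$.
Hence $\widetilde Q$ is a polynomial, and $D_{3N}\widetilde Q$ is integer-valued by Lemma \ref{lem:intval}(2).
By \eqref{eq:shift}, $F_j(t+k\ell)=\widetilde Q(t)+Q(t)g(t)$. Therefore
\[
\Delta_nF_j^{(\lambda)}(k\ell)=\Delta_n\widetilde Q^{(\lambda)}(0)+\sum_{m=0}^{\lambda}\Delta_nQ^{(\lambda-m)}(0)\cdot\binom\lambda m g^{(m)}(0).
\]
The numbers $\binom\lambda mg^{(m)}(0)$ lie in $\Lambda$, since $m\le s-2$, and they do not depend on $n$.
The numbers $\Delta_n\widetilde Q^{(\lambda)}(0)$ and $\Delta_nQ^{(\lambda-m)}(0)$ are integers by Lemma \ref{lem:intval}(1).
On the complex circle $|t|=1/2$ we have $|Q(t)|\le2^{5N}$ by \eqref{eq:P}, and $|r_k(t)|\le4k\ell\le N$.
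By Cauchy's inequalities and \eqref{eq:Delta}, these integers have usual absolute value at most $s^{O(n)}$.
\end{proof}

\section{Asymptotic estimates}\label{sec:asym}

We first choose the auxiliary function.

\begin{lemma}\label{lem:choice}
There are integers $c_{i,j}$, not all zero, with $|c_{i,j}|\le s^{O(n)}$, such that $f$ vanishes to order at least $b$ at each of the points $0,\ell,\ldots,(n-1)\ell$.
For this choice, all the numbers \eqref{eq:S} satisfy
\[
S_{k,\lambda}\in\Lambda\qquad\text{and}\qquad H(S_{k,\lambda})\le s^{O(n)}.
\]
\end{lemma}

\begin{proof}
We have $S_{k,\lambda}=\sum_{i,j}c_{i,j}\,\Delta_nF_j^{(i+\lambda)}(k\ell)$.
Since $h<s/2$, we have $i+\lambda\le s-2$, so Lemma \ref{lem:arith} applies to every term.
We require $S_{k,\lambda}=0$ for $0\le k<n$ and $0\le\lambda<b$.
In the basis of $\Lambda$, these are $dbn\le hn\le hN/2$ linear equations in the $hN$ unknowns $c_{i,j}$, with integer coefficients of absolute value at most $s^{O(n)}$.
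Lemma \ref{lem:Siegel} provides the $c_{i,j}$, and the last assertion follows from the triangle inequality for $H$.
\end{proof}

We keep this choice from now on.

\begin{lemma}\label{lem:small}
All the numbers \eqref{eq:S} satisfy $|S_{k,\lambda}|_K\le2^{-bn/2}\,s^{O(n)}$.
\end{lemma}

\begin{proof}
Write $\|F\|_\rho$ for the maximum of $|F(t)|_K$ on the disc $|t|_K\le\rho$.
If $K=\CC_p$, $\rho\in p^\Q$ and $F=\sum a_mt^m$ converges on this disc, then $\|F\|_\rho=\max_m|a_m|_p\rho^m$, and this value is attained on $|t|_p=\rho$ (see \cite[Chapter 6]{Rob}).
So the maximum principle and Cauchy's inequalities are available in both cases. Take
\[
(\rho,R)=(n,5n)\ \text{ if }K=\CC,\qquad(\rho,R)=(p^{-1},p^{-1/2})\ \text{ if }K=\CC_p.
\]

We first check that $\|f\|_R\le s^{O(n)}$.
In the classical case, $R=N$, and $\|F_j\|_{N+1/2}\le7(N+1)^22^{5N}$ by Lemma \ref{lem:g} and \eqref{eq:P}.
Moreover $\|F_j^{(i)}\|_R\le i!\,2^i\|F_j\|_{N+1/2}$.
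In the $p$-adic case, $\|P_j\|_R\le|(3N)!|_p^{-1}\le p^{3N}$, so $\|F_j^{(i)}\|_R\le R^{-i}p^{3N}\|g\|_R$.
In both cases the bound follows from \eqref{eq:f}, as $|c_{i,j}|_K\le s^{O(n)}$.

Next we apply the Schwarz lemma. Let $\Omega(t)=\prod_{k=0}^{n-1}(t-k\ell)^b$.
By Lemma \ref{lem:choice}, $f/\Omega$ is analytic on $|t|_K\le R$.
In the classical case, $|t-k\ell|$ is at most $2n$ for $|t|\le\rho$, and at least $4n$ for $|t|=R$.
In the $p$-adic case, $|t-k\ell|_p$ is at most $p^{-1}$ for $|t|_p\le\rho$, and equals $p^{-1/2}$ for $|t|_p=R$.
The ratio is at most $2^{-1/2}$ in both cases, so
\[
\|f\|_\rho\le\|\Omega\|_\rho\,\|f/\Omega\|_R\le2^{-bn/2}\|f\|_R.
\]

Finally, for $0\le k<n$, the disc with centre $k\ell$ and radius $1/\ell$ lies in the disc $|t|_K\le\rho$.
Hence $|S_{k,\lambda}|_K\le\Delta_n\,\lambda!\,\ell^\lambda\|f\|_\rho$, and we conclude by \eqref{eq:Delta}.
\end{proof}

\section{The nonvanishing property}\label{sec:nonv}

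We shall eliminate $g,g',\ldots,g^{(h-1)}$ from the shifts of $f$, leaving a nonzero polynomial of controlled degree.
Let $V$ be the $\Q(t)$-vector space with basis $1,Y_0,\ldots,Y_{h-1}$, where the $Y_i$ are indeterminates. Define $\tau\colon V\to V$ by
\[
\tau\Bigl(u(t)+\sum_ia_i(t)Y_i\Bigr)=u(t+\ell)+\sum_ia_i(t+\ell)\bigl(Y_i+r^{(i)}(t)\bigr).
\]
This map is additive, and $\tau(a(t)v)=a(t+\ell)\,\tau v$ for $a\in\Q(t)$ and $v\in V$.
Under the substitution $Y_i=g^{(i)}(t)$, it becomes the shift $t\mapsto t+\ell$.

\begin{lemma}\label{lem:Holder}
Every nonzero subspace $W\subset V$ with $\tau W\subset W$ contains $1$.
\end{lemma}

\begin{proof}
Suppose not. Then every nonzero element of $W$ involves some $Y_i$.
Choose $w=u+\sum_{i=0}^ea_iY_i\in W$ with $a_e=1$ and with $e$ as small as possible.
The element $\tau w-w$ of $W$ involves no $Y_i$ with $i\ge e$, so it is zero.
Thus the rational functions $a_i$ are periodic, hence constant, and
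\[
u(t)-u(t+\ell)=r^{(e)}(t)+\sum_{i<e}a_ir^{(i)}(t).
\]
Expand both sides in partial fractions, and add up the coefficients of $(t-\alpha)^{-e-1}$ over all $\alpha\in\CC$.
The left side gives $0$, and the right side gives $(-1)^ee!\cdot\#I\ne0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:nonv}
For all large $n$, the number $1$ is a $\Q$-linear combination of the numbers \eqref{eq:S}.
\end{lemma}

\begin{proof}
By \eqref{eq:f} and the Leibniz rule, $f=\sum_{i<h}A_ig^{(i)}$ with $A_i\in\Q[t]$ of degree at most $3N$.
If $i$ is the largest index with some $c_{i,j}\ne0$, then $A_i=\sum_jc_{i,j}P_j$, which is nonzero because the $P_j$ have distinct degrees.
So $v=\sum_iA_iY_i$ is a nonzero element of $V$.

Let $m\le h+1$ be maximal such that $v,\tau v,\ldots,\tau^{m-1}v$ are linearly independent over $\Q(t)$.
Their span contains $\tau^mv$, so it is stable under $\tau$. By Lemma \ref{lem:Holder}, it contains $1$.

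Let $q\in\Q[t]\setminus\{0\}$ be a common denominator of the $r_j^{(i)}$ with $0\le i,j\le h$. It does not depend on $n$. The vectors
\[
q\,\tau^jv=q(t)\sum_iA_i(t+j\ell)\bigl(Y_i+r_j^{(i)}(t)\bigr)\qquad(0\le j<m)
\]
have polynomial coordinates of degree at most $3N+\deg q$.
Let $E\in\Q[t]$ be a nonzero $m\times m$ minor of their coordinate matrix.
Since $1$ lies in their span, Cramer's rule gives $E=\sum_{j<m}E_j\,q\,\tau^jv$ with $E_j\in\Q[t]$.
Substituting $Y_i=g^{(i)}(t)$, we obtain
\begin{equation}\label{eq:E}
E(t)=\sum_{j=0}^{m-1}E_j(t)\,q(t)\,f(t+j\ell).
\end{equation}

By \eqref{eq:h}, for all large $n$ we have
\[
\deg E\le(h+1)(15\ell n+\deg q)<\frac s2\,(n-h).
\]
So $E^{(\lambda)}(k\ell)$ is a nonzero rational number for some $0\le k<n-h$ and $0\le\lambda<s/2$.
Differentiating \eqref{eq:E} expresses it as a $\Q$-linear combination of the numbers $f^{(\lambda')}((k+j)\ell)$ with $\lambda'\le\lambda$ and $0\le j\le h$.
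As $k+j<n$, each of these is a rational multiple of one of the numbers \eqref{eq:S}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:main_p}}\label{sec:proof}

\begin{proof}[Proof of Theorems \textup{\ref{thm:main}} and \textup{\ref{thm:main_p}}]
By Lemmas \ref{lem:choice} and \ref{lem:small}, there is a constant $C\ge1$, depending only on $\ell$, such that for all large $n$ the numbers $S_{k,\lambda}$ lie in $\Lambda$ and satisfy
\[
H(S_{k,\lambda})\le s^{Cn},\qquad|S_{k,\lambda}|_K\le2^{-bn/2}s^{Cn}.
\]
Lemma \ref{lem:nonv} allows us to apply Lemma \ref{lem:crit}, which yields
\[
2^{bn/2}\le d\cdot d!\,H(1)\cdot s^{C(d+1)n}.
\]
Taking $n$th roots and letting $n\to\infty$, we get $b\le2C(d+1)\log s/\log2\le6Cd\log s$.
By the definitions of $h$ and $b$,
\[
\frac{s}{40\ell}<h+1\le d(b+1)\le7Cd^2\log s.
\]
Hence
\[
d\ge\frac1{\sqrt{280\,C\ell}}\cdot\sqrt{\frac{s}{\log s}}.
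\]
This is Theorem \ref{thm:main} when $\ell=1$, and Theorem \ref{thm:main_p} when $\ell=p$.
\end{proof}

The last bound exceeds $(1.119356\cdot\log s)/(1+\log2)$ once $s$ is large in terms of $\ell$. This proves both parts of Theorem \ref{thm:Lai}.

\end{document}
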